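\documentclass{amsart}
\usepackage{amsfonts,amssymb}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\QI}{\mathrm{QI}}
\newcommand{\CA}{\mathcal A}
\newcommand{\CC}{\mathcal C}
\newcommand{\CD}{\mathcal D}
\newcommand{\CH}{\mathcal H}
\newcommand{\CP}{\mathcal P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hyp}{\mathbb H}

\title[Coarse rigidity of extensions]{Extensions of geometrically finite groups: Coarse rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the $\pi_1S$--extension $\Gamma$ of a parabolically geometrically finite subgroup of the mapping class group of a closed surface $S$. If the subgroup is neither virtually abelian nor convex cocompact, we prove that $\Gamma$ has finite index in its quasi-isometry group and is quasi-isometrically rigid. This applies to the surface-by-surface groups of Leininger and Reid. We deduce it from a superrigidity theorem, new even for lattice Veech groups: every coarse embedding between two such extensions is, on a finite index subgroup, a bounded distance from a homomorphism.
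\end{abstract}

\maketitle

\section{Introduction}

Throughout, $S$ denotes a closed oriented surface of genus two or more. Each subgroup $G$ of the mapping class group $\Mod(S)$ determines an extension
\[ 1\to\pi_1S\to\Gamma\to G\to 1, \]
where $\Gamma$ is the fundamental group of the $S$--bundle with monodromy $G$. This paper asks how much of the bundle can be recovered from the large scale geometry of $\Gamma$.

When $G$ is cyclic, very little can be. All pseudo-Anosov generators give groups quasi-isometric to $\Hyp^3$ (see \cite{Otal}), and all nontrivial multitwists give a single quasi-isometry type \cite{BN}. Larger groups behave differently. Farb and Mosher \cite{FM:SbF} proved that $\Gamma$ has finite index in its quasi-isometry group $\QI(\Gamma)$ when $G$ is a nonabelian free group that is convex cocompact. Mosher \cite[\S\S5--6]{Mosher:Problems} asked how far such rigidity extends, and called for a theory of geometric finiteness in $\Mod(S)$.

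Dowdall, Durham, Leininger and Sisto took up both problems for lattice Veech groups. They constructed an action of $\Gamma$ on a hyperbolic space \cite{DDLSI}, promoted it to a hierarchically hyperbolic structure, and deduced quasi-isometric rigidity \cite{DDLSII}. In the second paper they also introduced \emph{parabolically geometrically finite} groups (Definition~\ref{D:PGF}), and expressed the hope that rigidity could be extended to geometrically finite groups that are not virtually free. Our main theorem does this for their entire class, provided parabolics are present.

\begin{theorem}\label{T:main}
Suppose $G<\Mod(S)$ is parabolically geometrically finite, and is neither virtually abelian nor convex cocompact. Let $\Gamma$ be its extension group.
\begin{enumerate}
\item The natural map $\Gamma\to\QI(\Gamma)$ is injective with finite index image.
\item Every finitely generated group quasi-isometric to $\Gamma$ has a homomorphism to $\QI(\Gamma)$ with finite kernel and finite index image.
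\item Every coarse embedding $\Gamma\to\Gamma$ is a quasi-isometry.
\end{enumerate}
\end{theorem}

Parabolically geometrically finite groups include finitely generated Veech groups \cite{Tang}, Loa's free products of multitwist groups \cite{Loa}, and Udall's combinations \cite{Udall}. Among the last are the closed surface groups of Leininger and Reid \cite{LR}, whose extensions are fundamental groups of closed aspherical $4$--manifolds.

\begin{corollary}
Let $E$ be the surface bundle over a surface defined by a Leininger--Reid surface subgroup. Any finitely generated group quasi-isometric to $\pi_1E$ is commensurable with $\pi_1E$, after taking the quotient by a finite normal subgroup.
\end{corollary}

As in Schwartz's theorem on nonuniform rank one lattices \cite{Schwartz}, the rigidity comes from the cusps. We have not been able to treat convex cocompact groups. For convex cocompact surface groups, conclusion (1) would imply that no closed hyperbolic $4$--manifold is a surface bundle over a surface.

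We obtain Theorem~\ref{T:main} from a statement about coarse embeddings, in which the source need not be geometrically finite and the two surfaces may differ.

\begin{theorem}\label{T:super}
Suppose $G<\Mod(S)$ is parabolically geometrically finite, and $G'<\Mod(S')$ is any finitely generated group containing a pseudo-Anosov element and a nontrivial multitwist. Let $f\colon\Gamma'\to\Gamma$ be a coarse embedding of their extension groups. Then there are a finite index subgroup $\Gamma''<\Gamma'$ and an injective homomorphism $\Phi\colon\Gamma''\to\Gamma$ at bounded distance from $f|_{\Gamma''}$. Moreover, $\Phi(\Gamma''\cap\pi_1S')$ is a finite index subgroup of $\pi_1S$.
\end{theorem}

For the groups studied in \cite{DDLSI}, this takes the following form.

\begin{corollary}\label{C:Veech}
Let $\Gamma'$ and $\Gamma$ be the extensions of the Veech groups of two lattice surfaces. Then $\Gamma'$ coarsely embeds in $\Gamma$ if and only if the two flat surfaces have affinely equivalent finite unbranched covers. In that case $\Gamma'$ and $\Gamma$ are commensurable.
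\end{corollary}

Like the earlier rigidity proofs, ours first shows that fibers are preserved. Fiber preserving quasi-isometries were analyzed in general by Mosher \cite{Mosher:fiber}, so for quasi-isometries this first step is the main difficulty. Farb--Mosher \cite{FM:SbF} and Margolis \cite{Margolis} detect fibers by coarse separation, which requires $G$ to have infinitely many ends. The argument of \cite{DDLSII} uses quasi-flats in a hierarchically hyperbolic structure. Such structures have since been built for finitely generated Veech groups by Bongiovanni \cite{Bongiovanni}, who also announced quasi-isometric rigidity in that case, and for all parabolically geometrically finite groups with cyclic peripheral subgroups by Dowdall, Durham, Leininger, Russell and Sisto \cite{DDLRS}. We use no such structure on $\Gamma$, and we allow peripheral subgroups of any rank.

\subsection{Outline and proofs}
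After reviewing background in \S\ref{S:background}, we collect the properties of geometrically finite groups that we need in \S\ref{S:setup}. The hyperbolic space in this paper is the arc graph $\CA$ of the once-marked surface. In \S\ref{S:growth} we show that the elements of $\Gamma$ which move a point of $\CA$ slowly have arbitrarily small exponential growth rate.

A multitwist in $G'$ gives subgroups $F\times\Z<\Gamma'$ with $F$ free, and \S\ref{S:products} studies their images in $\Gamma$. Since $F$ grows exponentially, most of its rays make linear progress in $\CA$. This use of growth is adapted from Hume and Sisto \cite{HS}. Hyperbolicity then forces each $\Z$--line to have bounded image in $\CA$. A pigeonhole argument, in the spirit of the WWPD property of \cite{BBF}, shows that each such line follows an actual group of multitwists.

In \S\ref{S:fibers} we chain these products together and conclude that fibers go to fibers. One degenerate case is excluded by a separation argument of the kind introduced in \cite{BST}. Finally, in \S\ref{S:rigidity} we show that the induced map on circles at infinity respects the supports of multitwists. Two filling multicurves form a rigid pattern, and the theorems follow.

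\subsection{Conventions}
Finitely generated groups carry fixed word metrics, and $N_R(\cdot)$ denotes the closed $R$--neighborhood. The letter $C$ denotes a positive constant that may change from line to line. It depends only on the fixed surfaces and groups and on the parameters in the statement being proved.

\section{Definitions and background}\label{S:background}

\subsection{Coarse geometry}
A map $f$ of metric spaces is a \emph{coarse embedding} if
\[ \rho_-(d(x,y))\le d(f(x),f(y))\le\rho_+(d(x,y)) \]
for nondecreasing unbounded functions $\rho_\pm$, called its \emph{control functions}. A map is \emph{$L$--regular} if it is $L$--Lipschitz and at most $L$--to--one. A coarse embedding between two given finitely generated groups is $L$--regular for an integer $L$ depending only on the control functions.

We write $(x|y)_p$ for the Gromov product. The first lemma is a weak form of the stability of quasi-geodesics.

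\begin{lemma}\label{L:stability}
Let $(u_i)_{i\ge0}$ and $(v_i)_{i\ge0}$ be sequences in a $\delta$--hyperbolic geodesic space, with $u_0=v_0$ and with consecutive terms at most $L$ apart. Suppose that $\epsilon>0$ and $d(u_i,v_j)\ge\epsilon\max\{i,j\}-L$ for all $i,j$. Then $(u_n|v_n)_{u_0}$ is bounded in terms of $\delta$, $\epsilon$ and $L$.
\end{lemma}

\begin{proof}
As in the construction of visual metrics \cite[III.H.3]{BH}, there is $\kappa=\kappa(\delta)>0$ so that $e^{-\kappa(x_0|x_n)_p}\le 4\sum_{i=1}^n e^{-\kappa(x_{i-1}|x_i)_p}$ for all points $p,x_0,\dots,x_n$. Let $p$ be uniformly close to all three sides of a triangle with vertices $u_0,u_n,v_n$. It suffices to bound $R=d(u_0,p)$.

Put $\Delta=\min_i d(p,u_i)\le R$, so that $d(p,u_i)\ge\max\{\Delta,\epsilon i-L-R\}$. Since $(u_0|u_n)_p\le C$ and $(u_{i-1}|u_i)_p\ge d(p,u_i)-L$, we get
\[ 1\le C\sum_i e^{-\kappa d(p,u_i)}\le C(R+1)e^{-\kappa\Delta}. \]
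Thus some $u_i$, and likewise some $v_j$, lies within $C\log(R+2)$ of $p$. The hypothesis gives $i\le C\log(R+2)$. Hence $R\le Li+d(u_i,p)\le C\log(R+2)$, which bounds $R$.
\end{proof}

The next fact is well known.

\begin{lemma}\label{L:packing}
A coarse embedding $f\colon\Hyp^2\to\Hyp^2$ is a quasi-isometry, with constants depending only on its control functions.
\end{lemma}

\begin{proof}
After a uniformly bounded change, $f$ is continuous and proper. Identify both planes with $\mathbb R^2$ by exponential maps. On a large circle about the origin, the maps $x\mapsto f(x)-f(-sx)$, for $0\le s\le1$, never vanish. At $s=1$ the map is odd, so it has odd winding number. Taking $s=0$ shows that $f$ has nonzero degree, and hence is onto. A surjective coarse embedding of geodesic spaces is a quasi-isometry with controlled constants.
\end{proof}

\subsection{Extension groups and multitwists}\label{S:twists}
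See \cite{Primer} for this material. Write $\Pi=\pi_1S$, and let $\dot S$ be $S$ with a marked point. In the Birman exact sequence
\[ 1\to\Pi\to\Mod(\dot S)\xrightarrow{\ \pi\ }\Mod(S)\to1, \]
the extension of $G$ is $\Gamma=\pi^{-1}(G)$. Cosets of $\Pi$ are called \emph{fibers}. We choose generators so that $\pi\colon\Gamma\to G$ is $1$--Lipschitz. Conjugation on $\Pi$ gives a faithful action of $\Mod(\dot S)$ on the circle $\partial\Pi$ by orientation preserving homeomorphisms.

Fix a hyperbolic metric on $S$. For a multicurve $c$, let $\tilde c$ be the set of lifts of its geodesic components to $\Hyp^2$, also viewed as pairs of points of $\partial\Pi$. The complementary regions are the \emph{pieces} of $c$; they are the vertices of a tree. The stabilizer $F_v<\Pi$ of a piece $v$ is a nonabelian free group of finite rank. Its limit set $\Lambda_v$ is a Cantor set whose gaps correspond to the boundary lines of $v$.

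A \emph{multitwist} is a product of powers of Dehn twists in the components of a multicurve. Its \emph{support} consists of the curves with nonzero exponent, and it fixes a simple closed curve exactly when that curve does not cross the support. If $\tau$ is a multitwist with support contained in $c$ and $v$ is a piece of $c$, then $\tau$ has a unique lift $\tau_v\in\Mod(\dot S)$ centralizing $F_v$. This lift fixes $\Lambda_v$ pointwise. If pieces $v$ and $w$ meet along a line with stabilizer $\langle u\rangle<\Pi$, and $m$ is the exponent of $\tau$ at the corresponding curve, then
\begin{equation}\label{E:adjacent}
\tau_v=u^{\pm m}\tau_w.
\end{equation}

\begin{lemma}\label{L:dynamics}
Let $\tau_n$ be multitwists with support $c$, all of whose exponents tend to infinity in absolute value. Let $v$ be a piece of $c$. A point $p\in\partial\Pi$ lies outside $\Lambda_v$ if and only if it has a neighborhood whose images under $(\tau_n)_v$ have diameter tending to zero.
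\end{lemma}

\begin{proof}
If $p\in\Lambda_v$, every neighborhood of $p$ contains two points of $\Lambda_v$, and these are fixed. Otherwise $p$ lies in a gap. Let $w$ be the piece across the corresponding line, with $u$ as in \eqref{E:adjacent}. The set $\Lambda_w$ accumulates at both ends of the gap, so $p$ is interior to a compact subinterval $I$ of the gap with endpoints in $\Lambda_w$. Since $(\tau_n)_w$ preserves $I$, we have $(\tau_n)_vI=u^{m_n}I$ with $|m_n|\to\infty$.
\end{proof}

A \emph{crossing} of multicurves $c_1,c_2$ is a pair of oriented lines $\ell_1\in\tilde c_1$, $\ell_2\in\tilde c_2$ that cross. There are $4\,i(c_1,c_2)$ orbits of crossings under $\Pi$.

\begin{lemma}\label{L:pattern}
If $c_1$ and $c_2$ fill $S$, then the group of homeomorphisms of $\partial\Pi$ preserving both $\tilde c_1$ and $\tilde c_2$ acts freely on their crossings. In particular, it contains $\Pi$ with finite index.
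\end{lemma}

\begin{proof}
Suppose $h$ fixes the crossing $(\ell_1,\ell_2)$. The lines of $\tilde c_2$ crossing $\ell_1$ are ordered like $\Z$, and $h$ preserves this order, so it fixes the endpoints of each of them. The same holds with the indices exchanged. The union of all the lines is connected because $c_1$ and $c_2$ fill. So $h$ fixes every endpoint, and these are dense.
\end{proof}

\subsection{Subsurface projections}
We follow Masur and Minsky \cite{MM1,MM2}. A \emph{domain} of $S$ or $\dot S$ is an isotopy class of connected essential subsurface other than a pair of pants, where the marked point counts as a puncture. Annuli and the whole surface are allowed. Two domains \emph{overlap} if they are neither disjoint nor nested. A family of pairwise nonoverlapping domains has bounded size. The \emph{complexity} of a nonannular domain is the number of interior curves in a pants decomposition of it.

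Each domain $Y$ has a hyperbolic curve graph $\CC(Y)$. We write $d_Y(\cdot,\cdot)$ for the diameter of the union of two projections to $\CC(Y)$, and $d_\beta$ when $Y$ is an annulus with core $\beta$. \emph{Markings} are complete and clean, so each has a \emph{base} pants decomposition. The marking graph is locally finite, and the mapping class group acts on it properly and cocompactly. We use the following facts, in which all constants are independent of the domains.
\begin{itemize}
\item Projection to $\CC(Y)$ is coarsely Lipschitz on the marking graph. If $\beta,\beta'$ cut $Y$, then $d_Y(\beta,\beta')$ is bounded in terms of $i(\beta,\beta')$.
\item (Bounded geodesic image \cite{MM2}.) If every vertex of a geodesic in $\CC(S)$ cuts a proper domain $Y$, then the geodesic has bounded projection to $\CC(Y)$.
\item (Behrstock inequality \cite{Behrstock}.) There is $B$ so that
\[ \min\{d_Y(\nu,\partial Z),d_Z(\nu,\partial Y)\}\le B \]
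for every marking $\nu$ and all overlapping $Y,Z$.
\item (Acylindricity \cite{Bowditch:tight}.) For each $D$ there is $K$ so that, for nonannular $Y$, at most $K$ elements of $\Mod(Y)$ move by at most $D$ each of two given vertices of $\CC(Y)$ at distance at least $K$. Here boundary components are treated as punctures.
\end{itemize}

We also need hierarchies and their resolutions. The statement below summarizes results of \cite[\S\S4--6]{MM2}; see also \cite[\S5]{Minsky}. In it, $\CD$ is the set of domains of a hierarchy and $l_Y$ is the length of the geodesic in $\CC(Y)$. Part (2) records that each proper domain is a component domain of a simplex on another geodesic.

\begin{theorem}[Masur--Minsky]\label{T:hierarchy}
There is $K_0$ so that for any markings $\nu,\nu'$ of $\dot S$ there are a finite set $\CD$ of domains, containing $\dot S$, and integers $l_Y\ge0$ for $Y\in\CD$, with the following properties.
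\begin{enumerate}
\item Every domain with $d_Y(\nu,\nu')>K_0$ lies in $\CD$, and $|l_Y-d_Y(\nu,\nu')|\le K_0$ for $Y\in\CD$.
\item Each proper $Y\in\CD$ can be assigned a parent $Z\in\CD$ with $Y\subsetneq Z$, so that each $Z$ has at most $K_0(l_Z+1)$ children.
\item There are markings $\nu=\nu_0,\dots,\nu_k=\nu'$ with $d(\nu_i,\nu_{i+1})\le K_0$ and $k\le K_0d(\nu,\nu')+K_0$. Along this sequence the base changes at most $\sum l_Y$ times, where the sum is over nonannular $Y\in\CD$. For each $Y\in\CD$, the base of some $\nu_i$ contains $\partial Y$.
\end{enumerate}
\end{theorem}

Fix markings $\mu$ of $\dot S$ and $\bar\mu$ of $S$. Inside a projection distance, an element $x\in\Mod(\dot S)$ stands for $x\mu$, and $g\in\Mod(S)$ stands for $g\bar\mu$.

\subsection{The arc graph}
The vertices of the \emph{arc graph} $\CA$ are the isotopy classes of essential simple arcs in $\dot S$ with both ends at the marked point, and edges record disjointness. Fix a vertex $\alpha$, and write $d_\CA(x,y)=d_\CA(x\alpha,y\alpha)$ for $x,y\in\Mod(\dot S)$. Call a nonannular domain of $\dot S$ a \emph{witness} if it contains the marked point, and \emph{unmarked} otherwise.

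\begin{theorem}[Masur--Schleimer \cite{MS}]\label{T:arc}
The graph $\CA$ is hyperbolic. For each sufficiently large $K$, the distance $d_\CA(x,y)$ agrees with the sum of $d_Y(x,y)$ over all witnesses $Y$ with $d_Y(x,y)>K$, up to additive and multiplicative errors depending on $K$.
\end{theorem}

\section{Geometrically finite groups}\label{S:setup}

\begin{definition}[\cite{DDLSII}]\label{D:PGF}
A finitely generated group $G<\Mod(S)$ is \emph{parabolically geometrically finite} if it is hyperbolic relative to finitely many subgroups $H_i$, each having a finite index abelian subgroup $T_i$ consisting of multitwists, and its coned-off Cayley graph embeds equivariantly and quasi-isometrically in $\CC(S)$.
\end{definition}

Fix such a group $G$, with extension $\Gamma$, for the rest of the paper. We discard any finite $H_i$ and take $T_i$ normal in $H_i$. If no $H_i$ remains, then $G$ is convex cocompact \cite{Hamenstadt,KL}. Let $\hat d$ be the word metric on $G$ obtained by adding all elements of the $H_i$ to the generating set. Then orbit maps $(G,\hat d)\to\CC(S)$ are quasi-isometric embeddings.

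Let $\CP$ be the set of \emph{peripheral cosets} $gH_i$. For $P=gH_i$, put $G_P=gH_ig^{-1}$ and $T_P=gT_ig^{-1}$. Let $c_P$ be the multicurve formed by the supports of the elements of $T_P$. We use two standard properties of relatively hyperbolic groups \cite{Bowditch:rel,Osin,Tukia}.
\begin{itemize}
\item[(R1)] For distinct $P,Q\in\CP$, the diameter of $N_R(P)\cap N_R(Q)$ is bounded in terms of $R$. In particular, $G_P\cap G_Q$ is finite.
\item[(R2)] An infinite subgroup of $G$ either lies in some $G_P$ or contains an element whose powers are $\hat d$--unbounded.
\end{itemize}
An element of the second kind is pseudo-Anosov. Consequently:
\begin{itemize}
\item[(R3)] The stabilizer in $G$ of a curve is finite or lies in a unique $G_P$.
\end{itemize}
A \emph{twisting multicurve} is the support of a nontrivial multitwist in $G$. By (R3), each is contained in some $c_P$.

The estimates below are close to those used in \cite{Tang,Loa,Udall}. We include proofs for completeness.

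\begin{lemma}\label{L:step}
There is $C$ so that if $g,g'\in P\in\CP$, then $d_Y(g,g')\le C$ for every domain $Y$ of $S$ other than an annulus about a component of $c_P$. Furthermore, $d(g,g')$ is bounded in terms of $\max_{\beta\subset c_P}d_\beta(g,g')$.
\end{lemma}

\begin{proof}
We may assume $g=1$ and $g'\in T_i=T_P$. Add to $c_P$ finitely many curves filling those complementary components that are not pairs of pants. One of the resulting curves, say $\beta$, cuts $Y$. Since $g'$ fixes $\beta$, this curve has bounded intersection with both $\bar\mu$ and $g'\bar\mu$, which proves the first claim. For the second, $d_\beta(1,g')$ differs by a bounded amount from the absolute value of the exponent of $g'$ at $\beta\subset c_P$.
\end{proof}

\begin{lemma}\label{L:bounded}
There is $C$ so that $d_W(g,g')\le C$ for all $g,g'\in G$ and every proper nonannular domain $W$ of $S$.
\end{lemma}

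\begin{proof}
A $\hat d$--geodesic from $g$ to $g'$ maps to a uniform quasi-geodesic in $\CC(S)$. Fix a component $\beta$ of $\partial W$. Divide the path into three, possibly empty, subpaths so that the middle one has bounded length and the outer two stay far from $\beta$. We can arrange that the outer ones stay so far away that geodesics joining their endpoints remain at distance at least $2$ from $\beta$. Apply the bounded geodesic image theorem to these two subpaths. Each step of the middle subpath changes the projection to $\CC(W)$ by a bounded amount, by Lemma~\ref{L:step} and the Lipschitz property.
\end{proof}

\begin{lemma}\label{L:pairs}
For each $I$, there are finitely many $G$--orbits of pairs of twisting multicurves $(c,c')$ with $i(c,c')\le I$.
\end{lemma}

\begin{proof}
Let $c$ and $c'$ be the supports of $\tau\in G_P$ and $\tau'\in G_{P'}$. Take a shortest $\hat d$--path $g=g_0,\dots,g_n=g'$ from $P$ to $P'$. The numbers $i(g\bar\mu,c)$, $i(c,c')$ and $i(c',g'\bar\mu)$ are bounded, so $n\le C$. It suffices to bound the word length of each step.

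Suppose $g_j,g_{j+1}\in Q\in\CP$. By minimality, $Q\notin\{P,P'\}$ and no other step lies in $Q$. Let $\beta$ be a component of $c_Q$. Its stabilizer lies in $G_Q$ by (R3). Hence $\beta$ is not a component of $c_{Q'}$ for $Q'\ne Q$. Nor is it fixed by $\tau$ or $\tau'$, so it crosses both $c$ and $c'$. Therefore $d_\beta(g,g')\le C$. All other steps contribute a bounded amount to $d_\beta$, so $d_\beta(g_j,g_{j+1})\le C$. Now Lemma~\ref{L:step} bounds $d(g_j,g_{j+1})$.
\end{proof}

\section{Growth and the arc graph}\label{S:growth}

This section proves the counting estimate on which the rest of the paper depends. We write $d_\Gamma$ for the word metric of $\Gamma$.

\begin{theorem}\label{T:count}
For every $\eta>0$ there are $\epsilon>0$ and $M$ so that, for all $n\ge0$,
\[ \#\{x\in\Gamma\mid d_\Gamma(1,x)\le n\text{ and }d_\CA(1,x)\le\epsilon n\}\le Me^{\eta n}. \]
\end{theorem}

The arc graph does not see annuli or unmarked domains. Twisting in annuli will contribute little growth. Projections of $\Gamma$ to unmarked domains can be large, but we show that making them large is expensive.

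\begin{lemma}\label{L:sqrt}
There is $C$ so that $d_W(x,y)\le C\sqrt{d_\Gamma(x,y)}+C$ for all $x,y\in\Gamma$ and every unmarked domain $W$.
\end{lemma}

\begin{proof}
Forgetting the marked point identifies $W$ with a proper nonannular domain $\bar W$ of $S$, and $\CC(W)$ with $\CC(\bar W)$. Let $w\in\CC(W)$ be a curve in the projection of $\bar\mu$. For $z\in\Gamma$, let $\rho(z)$ be the distance from $z\mu$ to the set of markings whose base contains $\partial W$. We claim that
\begin{equation}\label{E:near}
d_W(z,w)\le C\rho(z)+C.
\end{equation}
Let $\nu$ be a closest such marking, and let $\beta$ be a base curve of $\nu$ interior to $W$. Then $d_W(z,\beta)\le C\rho(z)+C$. Choose $z'\in\Mod(\dot S)$ with $z'\mu$ uniformly close to $\nu$. The image $\bar\beta$ of $\beta$ in $S$ has bounded intersection with $\pi(z')\bar\mu$, so $d_{\bar W}(\bar\beta,\pi(z'))\le C$. Since $\pi$ is Lipschitz, $d_{\bar W}(\pi(z'),\pi(z))\le C\rho(z)+C$. Finally $d_{\bar W}(\pi(z),1)\le C$ by Lemma~\ref{L:bounded}. This proves \eqref{E:near}.

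On the other hand, parts (1) and (3) of Theorem~\ref{T:hierarchy} give a constant $C_1$ so that, for $r\ge1$ and $z,z'\in\Gamma$,
\begin{equation}\label{E:far}
\rho(z)>C_1r\ \text{ and }\ d_\Gamma(z,z')\le r\quad\Longrightarrow\quad d_W(z,z')\le K_0.
\end{equation}

Assume $x\ne y$, and put $r=\lceil\sqrt{d_\Gamma(x,y)}\rceil$. Choose points $x=z_0,\dots,z_r=y$ of $\Gamma$ with consecutive distances at most $r$. If $\rho(z_i)>C_1r$ for all $i$, then $d_W(x,y)\le K_0r$ by \eqref{E:far}. Otherwise, let $i$ and $j$ be the first and last indices at which $\rho\le C_1r$. Then \eqref{E:far} bounds $d_W(x,z_i)$ and $d_W(z_j,y)$ by $Cr$, and \eqref{E:near} bounds $d_W(z_i,z_j)$ by $Cr$.
\end{proof}

\begin{lemma}\label{L:squares}
There are $K$ and $C$ so that for all $x,y\in\Gamma$,
\[ \sum_W d_W(x,y)^2\le C\,d_\Gamma(x,y), \]
where the sum is over unmarked domains with $d_W(x,y)>K$.
\end{lemma}

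\begin{proof}
Take $K$ large compared to $B$ and the constant of Lemma~\ref{L:sqrt}. For $W$ in the sum, call $z\in\Gamma$ \emph{active for $W$} if $d_W(x,z)>2B$ and $d_W(z,y)>2B$.

No $z$ is active for two overlapping domains $W,W'$. Otherwise, by the Behrstock inequality, we may assume $d_W(z,\partial W')\le B$. Then $d_W(x,\partial W')$ and $d_W(y,\partial W')$ both exceed $B$. Two more applications of the inequality give $d_{W'}(x,y)\le2B$, a contradiction. So each $z$ is active for boundedly many domains.

Let $x=z_0,\dots,z_n=y$ be a geodesic in $\Gamma$. Given $W$, let $j$ be the first index with $d_W(z_j,y)\le2B$, and let $i$ be the last index before $j$ with $d_W(x,z_i)\le2B$. The vertices strictly between $z_i$ and $z_j$ are active for $W$. Since $d_W(z_i,z_j)\ge d_W(x,y)-4B$, Lemma~\ref{L:sqrt} shows that there are at least $d_W(x,y)^2/C$ of them. Summing over $W$ proves the lemma.
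\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:count}]
In this proof $C$ is independent of $\eta$ and $\epsilon$. Let $0<\epsilon\le1$. By enlarging $M$ at the end, we may assume $\epsilon n\ge1$. Fix $K$ large enough for Theorem~\ref{T:arc} and Lemma~\ref{L:squares}, and let $\xi$ be the complexity of $\dot S$.

Let $x$ be in the set being counted, and apply Theorem~\ref{T:hierarchy} to $\mu$ and $x\mu$. For $0\le j<\xi$, let $L_j$ be the sum of $l_Y+1$ over nonannular $Y\in\CD$ of complexity at least $\xi-j$. Since $\dot S$ is a witness, $L_0\le C\epsilon n$.

For $j\ge1$, there are at most $K_0L_{j-1}$ domains of complexity $\xi-j$ in $\CD$. Their contribution to $L_j$ splits into three parts.
\begin{itemize}
\item Those with $d_Y(1,x)\le K$ contribute at most $CL_{j-1}$.
\item The remaining witnesses contribute at most $C\epsilon n$, by Theorem~\ref{T:arc}.
\item The remaining unmarked domains contribute at most $C\sqrt{L_{j-1}n}$, by Lemma~\ref{L:squares} and the Cauchy--Schwarz inequality.
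\end{itemize}
By induction $L_j\le C\epsilon^{2^{-j}}n$. Thus $L_{\xi-1}\le\theta n$, where $\theta=\theta(\epsilon)$ tends to $0$ with $\epsilon$.

Put $m=\lfloor\theta n\rfloor+1$. The sequence in Theorem~\ref{T:hierarchy}(3) splits into $m$ runs, some possibly empty, on each of which the base is constant. Their lengths satisfy $k_1+\dots+k_m\le C_2n$ for a fixed constant $C_2$. A marking with given base is determined, up to boundedly many choices, by its projections to the $\xi$ base annuli. So once $k_i$ and the marking reached before the $i$th run are known, there are at most $C(1+k_i)^\xi$ possibilities for the marking reached at its end. For any $s>0$, the number of possibilities for $x\mu$ is therefore at most
\[ \sum_{k_1+\dots+k_m\le C_2n}\ \prod_{i=1}^mC(1+k_i)^\xi\le e^{sC_2n}Z(s)^m,\qquad Z(s)=\sum_{k\ge0}C(1+k)^\xi e^{-sk}. \]
Take $s=\eta/(2C_2)$, and then take $\epsilon$ so small that $Z(s)^\theta\le e^{\eta/2}$. Since $\mu$ has finite stabilizer, the theorem follows.
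\end{proof}

\section{Products in $\Gamma$}\label{S:products}

For a witness $Y$, let $\Gamma^Y$ be the group of elements of $\Gamma$ that preserve $Y$ and restrict to the trivial element of $\Mod(Y)$. Each is represented by a homeomorphism that is the identity on $Y$.

Filling in the marked point turns $Y$ into an essential subsurface $\bar Y\subset S$ of negative Euler characteristic. The group $\Gamma^Y$ centralizes the nonabelian subgroup $\pi_1\bar Y<\Pi$, so it fixes infinitely many points of $\partial\Pi$. It follows that $\Gamma^Y$ is torsion free and meets $\Pi$ trivially. In particular, $\pi$ is injective on $\Gamma^Y$.

In this section $F$ is a nonabelian free group of finite rank, with the word metric of a basis. Our goal is the following.

\begin{theorem}\label{T:products}
For each $L$ there is $R$ so that for every $L$--regular map $\phi\colon F\times\Z\to\Gamma$ there is $P\in\CP$ with the following properties.
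\begin{enumerate}
\item The image of $\pi\circ\phi$ lies in $N_R(P)$.
\item For each $t\in F$ there is a witness $Y$, with $\pi(\Gamma^Y)<G_P$, so that $\phi(\{t\}\times\Z)$ lies in finitely many right cosets of $\Gamma^Y$. In particular, the map $k\mapsto\pi\phi(t,k)$ is finite-to-one.
\end{enumerate}
\end{theorem}

We first show that the $\Z$--direction is invisible in the arc graph.

\begin{proposition}\label{P:lines}
For each $L$ there are $D$ and $\epsilon>0$ so that for every $L$--regular map $\phi\colon F\times\Z\to\Gamma$ and every $t\in F$:
\begin{enumerate}
\item $d_\CA(\phi(t,k),\phi(t,l))\le D$ for all $k,l\in\Z$;
\item for each integer $i\ge0$, some $t'\in F$ at distance $i$ from $t$ satisfies $d_\CA(\phi(t,0),\phi(t',0))\ge\epsilon i-D$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a $4$--valent subtree of the Cayley graph of $F$ through $t$, and three of its edges at $t$. Let $\omega^1,\omega^2,\omega^3$ be independent random geodesic rays in this subtree that begin with these edges and then turn uniformly at random. For $i\ge1$, the vertex $\omega^a_i$ is uniformly distributed on a set of size $3^{i-1}$.

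Fix $k\in\Z$, indices $a\ne b$, and $0\le j\le i$ with $i\ge1$. The points $\phi(\omega^a_i,k)$ and $\phi(\omega^b_j,k)$ are at most $2Li$ apart in $\Gamma$. Condition on $\omega^b$ and apply Theorem~\ref{T:count} with $n=2Li$ and $e^{2L\eta}=3/2$. Since $\phi$ is at most $L$--to--one, we obtain $\epsilon>0$ so that
\[ \operatorname{Prob}\big[d_\CA(\phi(\omega^a_i,k),\phi(\omega^b_j,k))\le\epsilon i\big]\le LM(3/2)^i\,3^{1-i}=3LM\,2^{-i}. \]
Choose $i_0$ so that the sum of these bounds over all $a\ne b$, $i\ge i_0$ and $j\le i$ is less than $1/2$. Then, with probability greater than $1/2$,
\begin{equation}\label{E:diverge}
d_\CA(\phi(\omega^a_i,k),\phi(\omega^b_j,k))\ge\epsilon\max\{i,j\}-\epsilon i_0\quad\text{for all $a\ne b$ and $i,j\ge0$}.
\end{equation}
Taking $j=k=0$ proves (2).

Given $k$ and $l$, there are three rays for which \eqref{E:diverge} holds at both levels. In $\CA$, put
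\[ p=\phi(t,k)\alpha,\quad q=\phi(t,l)\alpha,\quad u^a=\phi(\omega^a_n,k)\alpha,\quad v^a=\phi(\omega^a_n,l)\alpha. \]
By Lemma~\ref{L:stability}, $(u^a|u^b)_p\le C$ and $(v^a|v^b)_q\le C$ for $a\ne b$, with $C$ independent of $k$, $l$ and $n$. As $n\to\infty$, the distance $d_\CA(u^a,v^a)$ stays bounded while $d_\CA(p,u^a)\to\infty$. Thus $(u^a|v^a)_p\to\infty$, and hyperbolicity gives $(v^a|v^b)_p\le C$ for large $n$. So $p$ and $q$ are both uniformly close to all three sides of a triangle with vertices $v^1,v^2,v^3$. This proves (1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:products}]
By Proposition~\ref{P:lines}(1) and Theorem~\ref{T:arc}, there is $D_1=D_1(L)$ so that
\[ d_Y(\phi(t,k),\phi(t,l))\le D_1 \]
for every witness $Y$ and all $t,k,l$. Choose $K_1>K_0+2D_1$ large enough that acylindricity, for displacement $2D_1$, applies to projections at distance at least $K_1$.

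Fix $t\in F$. By Proposition~\ref{P:lines}(2) and Theorem~\ref{T:arc}, there are $t'\in F$ with $d(t,t')\le C$ and a witness $Y$ such that $d_Y(x_0,y_0)\ge K_1$, where
\[ x_k=\phi(t,k),\qquad y_k=\phi(t',k). \]
It follows that $d_Y(x_k,y_k)>K_0$ for all $k$.

Color the integer $k$ by the pair $(x_k^{-1}y_k,\ x_k^{-1}Y)$. The first entry has bounded word length. For each value $s$ of it, the second entry is one of the finitely many domains $Z$ with $d_Z(1,s)>K_0$. So the number of colors is bounded in terms of $L$.

Suppose $k$ and $l$ have the same color. Then $\gamma=x_lx_k^{-1}$ preserves $Y$ and sends $(x_k,y_k)$ to $(x_l,y_l)$. Hence
\[ d_Y(x_0,\gamma x_0)\le d_Y(x_0,x_l)+d_Y(\gamma x_k,\gamma x_0)\le2D_1, \]
and likewise $d_Y(y_0,\gamma y_0)\le2D_1$. By acylindricity there are boundedly many possibilities for the image of $\gamma$ in $\Mod(Y)$. We conclude that the $x_k$ lie in at most $q$ right cosets of $\Gamma^Y$, where $q$ depends only on $L$.

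Since $\phi$ is finite-to-one, $\Gamma^Y$ is infinite, and so $Y\ne\dot S$. The infinite group $\pi(\Gamma^Y)$ fixes each component of $\partial\bar Y$. By (R3) it lies in $G_P$ for a unique $P=P_t\in\CP$.

Next we bound $d(\pi(x_k),P)$. Take $L$ to be an integer. Among any $qL+1$ consecutive integers there are $l,l'$ with $1\ne x_lx_{l'}^{-1}\in\Gamma^Y$. The element $\pi(x_{l'}^{-1}x_l)$ has infinite order and bounded word length, and it stabilizes $\pi(x_{l'})^{-1}P$. By (R1), an infinite order element stabilizes at most one peripheral coset. So $\pi(x_{l'})^{-1}P$ belongs to a finite set depending only on $L$. It follows that $d(\pi(x_k),P)\le R$ for all $k$, with $R=R(L)$.

Finally, the sets $\pi\phi(\{t\}\times\Z)$ are infinite and lie at finite Hausdorff distance from one another. So (R1) shows that $P_t$ does not depend on $t$.
\end{proof}

\section{Preservation of fibers}\label{S:fibers}

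From now on $G'<\Mod(S')$ and $f\colon\Gamma'\to\Gamma$ are as in Theorem~\ref{T:super}. Primes indicate objects associated with $S'$. A constant is \emph{uniform} if it depends on $f$ only through its control functions.

\begin{theorem}\label{T:fibers}
The sets $\pi f(x\Pi')$, for $x\in\Gamma'$, have uniformly bounded diameter.
\end{theorem}

We will trap the image of each fiber near two different peripheral cosets. The first step concerns the graph manifold groups in $\Gamma'$.

\begin{lemma}\label{L:graph}
Let $\tau\in G'$ be a nontrivial multitwist. There is a uniform $R$ so that for each $x\in\Gamma'$ there is $P(x)\in\CP$ with
\[ \pi f\big(x\cdot(\pi')^{-1}\langle\tau\rangle\big)\subset N_R(P(x)). \]
\end{lemma}

\begin{proof}
For each piece $v$ of the support of $\tau$, the map $F_v\times\Z\to\Gamma$ given by $(t,k)\mapsto f(xt\tau_v^k)$ is regular. Theorem~\ref{T:products} provides a peripheral coset $P_v$ for it. If $w$ is adjacent to $v$, then $\tau_w\in F_v\times\langle\tau_v\rangle$ by \eqref{E:adjacent}. So the infinite set $\pi f(x\langle\tau_w\rangle)$ lies in bounded neighborhoods of both $P_v$ and $P_w$, and $P_v=P_w$ by (R1). Thus all the $P_v$ equal a single coset $P(x)$.

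Fix one piece $v$. Every element of $x\cdot(\pi')^{-1}\langle\tau\rangle$ has the form $xu\tau_v^k$ with $u\in\Pi'$. The map $(t,k)\mapsto f(xut\tau_v^k)$ is $L$--regular for a uniform $L$, independent of $x$ and $u$. Its projection therefore lies in a uniform neighborhood of a peripheral coset. Since $xu\tau_v^k=x\tau_{uv}^ku$, that coset is $P_{uv}=P(x)$.
\end{proof}

The second step uses the pseudo-Anosov element of $G'$.

\begin{lemma}\label{L:escape}
For each $R$ there is a uniform $r$ so that $\pi f$ maps no ball of radius $r$ in $\Gamma'$ into the $R$--neighborhood of a peripheral coset.
\end{lemma}

\begin{proof}
Suppose a ball of radius $r$ is mapped in this way. We must bound $r$. The extension of a pseudo-Anosov cyclic subgroup of $G'$ is quasi-isometric to $\Hyp^3$ by Thurston's theorem \cite{Otal}. A horosphere then provides a $C$--regular map from an $m\times m$ square grid into our ball, with $m\ge e^{r/C}$ once $r$ is large. We will cut this grid in half using only polynomially many vertices.

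After translating and changing $f$ by a bounded amount, we may assume that it maps the ball into $\pi^{-1}(T)$, where $T=T_i$ for some $i$, and sends the center to $1$. Lifting the multitwists in $T$ so as to fix a common piece identifies this group with $\Pi\rtimes T$. Let $k$ be the rank of $T$. A multitwist changes a loop by inserting a power of a curve at each crossing, so for fixed $w\in\Pi$ the word length of $a(w)$ grows at most linearly in that of $a\in T$. Right multiplication by $wb$ takes $ua$ to $(u\,a(w))(ab)$. Hence every element $ua$ in the image of the ball satisfies
\[ |a|_T\le Cr\qquad\text{and}\qquad|u|_\Pi\le Cr^2. \]

Fix $o\in\Hyp^2$. Place each grid vertex with image $ua$ at the point $uo$, and draw each grid edge as a geodesic segment. The drawing lies in a disk of radius $Cr^2$, and at most $Cr^k$ vertices are placed at any one point. Each edge leaving $uo$ is the $u$--translate of a segment $[o,a(w)o]$, with $w$ in a fixed finite set. There are at most $Cr^k$ such model segments, each of length at most $Cr$.

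Choose a geodesic line so that each of its open sides contains at most half of the grid vertices. Its intersection with the disk is covered by $Cr^2$ unit balls. For each ball and each model segment, at most $Cr$ elements $u\in\Pi$ translate the segment to meet the ball. So at most $Cr^{2k+3}$ grid vertices belong to an edge that meets the line. Deleting them leaves components with at most $m^2/2$ vertices each.

On the other hand, deleting fewer than $m/4$ vertices leaves a full column and more than $3m/4$ full rows, and these lie in one component. Therefore $e^{r/C}\le m\le Cr^{2k+3}$, which bounds $r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:fibers}]
Fix a nontrivial multitwist in $G'$. Take $R$ from Lemma~\ref{L:graph} and $r$ from Lemma~\ref{L:escape}. Given $x\in\Gamma'$, there must be $y$ with $d(x,y)\le r$ and $P(y)\ne P(x)$. The fibers $x\Pi'$ and $y\Pi'$ are at Hausdorff distance at most $r$. If $f$ is $L$--Lipschitz, then
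\[ \pi f(x\Pi')\subset N_R(P(x))\cap N_{R+Lr}(P(y)), \]
and the theorem follows from (R1).
\end{proof}

\section{Rigidity}\label{S:rigidity}

\subsection{The boundary map}
By Theorem~\ref{T:fibers}, the restriction of $f$ to $\Pi'$ is a bounded distance from a coarse embedding $\Pi'\to\Pi$. This is a quasi-isometry by Lemma~\ref{L:packing}, so it induces a homeomorphism
\[ h_f\colon\partial\Pi'\to\partial\Pi. \]
The map $h_f$ is unchanged when $f$ is moved a bounded distance. The construction respects composition, and left multiplication by a group element induces the usual action of that element on the circle.

If $f(1)=1$, then the quasi-isometry $\Pi'\to\Pi$ has uniform constants and can be taken to fix the identity. Thus, for given control functions, the maps $h_f$ with $f(1)=1$ lie in a compact set of homeomorphisms. For any $f$ and any $x\in\Gamma'$, this applies to the coarse embedding $y\mapsto f(x)^{-1}f(xy)$, whose boundary map is
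\begin{equation}\label{E:renormalize}
f(x)^{-1}\circ h_f\circ x.
\end{equation}

\begin{proposition}\label{P:curves}
Suppose $f(1)=1$, and let $c$ be the support of a nontrivial multitwist $\tau\in G'$. Then $h_f(\tilde c)=\tilde e$ for a twisting multicurve $e$ of $G$. Moreover, $e\subset c_P$ for some $P\in\CP$ at uniformly bounded distance from $1$.
\end{proposition}

\begin{proof}
Let $P=P(1)$ be given by Lemma~\ref{L:graph}. For each piece $v$ of $c$, Theorem~\ref{T:products} gives a witness $Y_v$ so that the elements $f(\tau_v^n)$ lie in finitely many right cosets of
\[ B_v=\Gamma^{Y_v}\cap\pi^{-1}(T_P). \]
Here we have used that $T_P$ has finite index in $G_P$.

Fix a piece $v_0$. Pass to a sequence of integers $n\to\infty$ along which $\pi f(\tau_{v_0}^n)=a_nb$, where $b$ is fixed, $a_n\in T_P$, and each exponent of $a_n$ is either constant or tends to infinity in absolute value. Let $e\subset c_P$ consist of the curves of the second kind. It is nonempty because $n\mapsto a_n$ is finite-to-one. It is a twisting multicurve, being the support of $a_na_m^{-1}$ for fixed $m$ and large $n$.

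Now let $v$ be any piece of $c$. The elements $\tau_v^n$ and $\tau_{v_0}^n$ lie in the same fiber. So, by Theorem~\ref{T:fibers}, we may pass to a further subsequence along which both $\pi(f(\tau_{v_0}^n)^{-1}f(\tau_v^n))$ and the coset $B_vf(\tau_v^n)$ are constant. Fix $m$ in this subsequence and put
\[ x_n=f(\tau_v^n)f(\tau_v^m)^{-1}\in B_v,\qquad\text{so that}\qquad\pi(x_n)=a_na_m^{-1}. \]

These multitwists fix every simple closed curve in $\bar Y_v$, including its boundary components. Hence $e$ crosses none of these curves, and $\pi_1\bar Y_v<F_w$ for some piece $w$ of $e$. The lifts $x_n$ and $(a_na_m^{-1})_w$ differ by an element of $\Pi$ that centralizes the nonabelian group $\pi_1\bar Y_v$. They are therefore equal.

By \eqref{E:renormalize}, the homeomorphisms $k_n=x_n^{-1}h_f\tau_v^n$ lie in a compact set. Since $x_n^{-1}h_f=k_n\tau_v^{-n}$, a subset $U\subset\partial\Pi'$ is shrunk to diameter zero by the maps $\tau_v^{-n}$ exactly when $h_f(U)$ is shrunk to diameter zero by the maps $x_n^{-1}$. Lemma~\ref{L:dynamics}, applied on both circles, gives $h_f(\Lambda_v)=\Lambda_w$.

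So $h_f$ carries the boundary lines of each piece of $c$ bijectively to those of a piece of $e$. Distinct adjacent pieces go to distinct adjacent pieces. The induced map of trees is thus locally bijective, hence an isomorphism, and $h_f(\tilde c)=\tilde e$.
\end{proof}

\begin{theorem}\label{T:finite}
For given control functions, only finitely many homeomorphisms $h_f$ arise from coarse embeddings $f\colon\Gamma'\to\Gamma$ with $f(1)=1$.
\end{theorem}

\begin{proof}
Conjugating a multitwist by a high power of a pseudo-Anosov element gives two multitwists in $G'$ whose supports $c_1,c_2$ fill $S'$. By Proposition~\ref{P:curves}, $h_f(\tilde c_i)=\tilde e_i$. Only finitely many peripheral cosets meet a given ball, so there are finitely many possibilities for $(e_1,e_2)$.

Fix a crossing of $c_1,c_2$. Its image under $h_f$ is a crossing of $e_1,e_2$ whose four endpoints lie in a fixed compact set of distinct quadruples. There are finitely many such crossings. By Lemma~\ref{L:pattern}, the pair $(e_1,e_2)$ and this image crossing determine $h_f$.
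\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{T:super}]
Put $h=h_f$. By \eqref{E:renormalize} and Theorem~\ref{T:finite}, the set
\[ \{f(x)^{-1}hx\mid x\in\Gamma'\} \]
is finite. So the set of homeomorphisms $\Gamma h$ has finite orbit under precomposition by $\Gamma'$. Its stabilizer $\Gamma''$ has finite index, and $\Phi(x)=hxh^{-1}$ defines an injective homomorphism $\Gamma''\to\Gamma$. The elements $f(x)^{-1}\Phi(x)$ take finitely many values, so $\Phi$ is a bounded distance from $f|_{\Gamma''}$.

Since $\Mod(S)$ is virtually torsion free, we may shrink $\Gamma''$ so that $\pi\Phi(\Gamma'')$ is torsion free. The subgroup $\pi\Phi(\Gamma''\cap\Pi')$ is bounded by Theorem~\ref{T:fibers}, and hence trivial. Thus $\Phi(\Gamma''\cap\Pi')$ is a closed surface subgroup of $\Pi$, and so has finite index.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
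Because $G$ is not convex cocompact, it contains a nontrivial multitwist. Because it is not virtually abelian, it contains a pseudo-Anosov element by (R2). So the results above apply with $G'=G$.

Let $\CH$ be the set of all $h_f$, as $f$ ranges over coarse embeddings $\Gamma\to\Gamma$. This set is closed under composition and contains $\Gamma$. By Proposition~\ref{P:curves}, each $h\in\CH$ sends $\tilde c$, for any twisting multicurve $c$, to $\tilde e$ for a twisting multicurve $e$. We claim that $\CH$ is a group in which $\Gamma$ has finite index.

Fix twisting multicurves $c_1,c_2$ that fill. Let $\hat\Pi$ be the group of homeomorphisms of $\partial\Pi$ that preserve $\tilde c$ for every twisting multicurve $c$. By Lemma~\ref{L:pattern}, it contains $\Pi$ with finite index. For $h\in\CH$ we have $h^{-1}\hat\Pi h<\hat\Pi$. This subgroup has finite index, because it is virtually a closed surface group. The index is $1$, because the two groups are isomorphic and have nonzero rational Euler characteristic. So $h$ normalizes $\hat\Pi$.

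Write $h(\tilde c_i)=\tilde e_i$. Then $h$ induces a bijection between the $\hat\Pi$--orbits of crossings of $c_1,c_2$ and those of $e_1,e_2$. Consequently
\[ i(e_1,e_2)\le[\hat\Pi:\Pi]\,i(c_1,c_2). \]
By Lemma~\ref{L:pairs}, the pairs $(e_1,e_2)$ that arise fall into finitely many $G$--orbits. Each pair has finitely many $\Pi$--orbits of crossings. So Lemma~\ref{L:pattern} shows that $\CH$ is a finite union of cosets $\Gamma h$. In particular, any $h\in\CH$ satisfies $\Gamma h^m=\Gamma h^n$ for some $m>n\geq 0$. Then $h^{m-n}\in\Gamma$, and so $h^{-1}\in\CH$. This proves the claim.

Give $\CH$ a word metric, so that the inclusion $\Gamma\to\CH$ is a quasi-isometry. By \eqref{E:renormalize} and Theorem~\ref{T:finite}, every coarse embedding $f\colon\Gamma\to\Gamma$ satisfies
\begin{equation}\label{E:close}
d_\CH(f(x),h_fx)\le C\qquad\text{for all }x\in\Gamma,
\end{equation}
where $C$ is uniform. Thus $f$ is a bounded distance from a left multiplication of $\CH$, which proves (3). It also follows that $f\mapsto h_f$ induces an isomorphism $\QI(\Gamma)\to\CH$ restricting to the identity on $\Gamma$, which proves (1).

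For (2), let $\Lambda$ be a finitely generated group and $\psi\colon\Lambda\to\Gamma$ a quasi-isometry with $\psi(1)=1$. Transporting the left multiplications of $\Lambda$ by $\psi$ gives quasi-isometries $f_\lambda$ of $\Gamma$ with common constants, and $\lambda\mapsto h_{f_\lambda}$ is a homomorphism $\Lambda\to\CH$. By \eqref{E:close}, $h_{f_\lambda}$ is a bounded distance from $f_\lambda(1)$, and hence from $\psi(\lambda)$. So this homomorphism is a quasi-isometry. It therefore has finite kernel and finite index image.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:Veech}]
Lattice Veech groups are parabolically geometrically finite \cite{Tang}, and they contain both multitwists and pseudo-Anosov elements. Given a coarse embedding, the homomorphism $\Phi$ of Theorem~\ref{T:super} identifies a finite cover of $S'$ with a finite cover of $S$. Choose $x\in\Gamma''$ with $\pi'(x)$ pseudo-Anosov. On the common cover, $x$ induces a pseudo-Anosov class that lifts both $\pi'(x)$ and $\pi\Phi(x)$. This class has an affine representative for each of the two pulled back flat structures. Its invariant measured foliations determine each structure up to affine deformation, so the two are affinely equivalent.

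Conversely, let $S''\to S$ be a finite cover of a lattice surface. The affine maps that lift to $S''$ form a lattice, so they give a finite index subgroup of the Veech group of $S''$. The normalizer of $\pi_1S''$ in $\Gamma$ therefore has finite index in both $\Gamma$ and the extension group for $S''$. Affinely equivalent surfaces have isomorphic extension groups, so $\Gamma'$ and $\Gamma$ are commensurable.
\end{proof}

\end{document}
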